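\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\p{\mathbb P}
\newcommand\pid{\mathfrak p}
\newcommand\dpid{\delta_{\mathfrak p}}
\newcommand\rk{\operatorname{rk}}
\newcommand\tr{\operatorname{tr}}

\title[Finite orbits and good reduction]{Finite orbits of rational functions with $s$ places of bad reduction have at most $s^{4/3+o(1)}$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P05, 37P35 (primary), 11G50 (secondary)}

\begin{document}

\begin{abstract}
Fix a number field $K$. We prove that a finite $K$-rational orbit of a rational function of arbitrary degree, with good reduction outside $s$ places, has $O_K(s^{4/3}(\log s)^{5/3})$ points. When the cycle in the orbit has length at most $\sqrt s\log s$, we obtain the optimal bound $O_K(s\log s)$. Over $\Q$, for cycles of length at most $\sqrt s$, the largest possible orbit has $(1+o(1))s\log s$ points.
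\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $D$ and let $\phi\colon\p_1\to\p_1$ be a nonconstant rational function over $K$. A point $P\in\p_1(K)$ is \emph{preperiodic} when its orbit $O_\phi(P)=\{\phi^i(P)\mid i\ge0\}$ is finite. Such an orbit consists of a \emph{tail} of $t\geq0$ non-periodic points, followed by a \emph{cycle} of length $n$. The Uniform Boundedness Conjecture of Morton and Silverman \cite{MS1} predicts a bound for $t+n$ in terms of $D$ and $\deg\phi$. We study bounds in which the degree of $\phi$ is replaced by the number of its places of bad reduction.

The map $\phi$ has \emph{good reduction} at a prime $\pid$ if it is given by two forms of equal degree with $\pid$-integral coefficients whose resultant is a $\pid$-unit. Throughout, $S$ is a finite set of places that contains the archimedean ones, $s=|S|$, and $\phi$ has good reduction outside $S$.

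Morton and Silverman \cite[Corollary B]{MS1} bounded $n$ by a quantity of order $(s\log s)^{4D}$. Canci \cite{C} bounded the whole orbit in terms of $s$, and Canci and Paladino \cite[Theorem 1]{CP} improved his estimate to
\begin{equation}\label{cp}
|O_\phi(P)|\le\max\left\{(2^{16s-8}+3)[12s\log(5s)]^{D},\ [12(s+2)\log(5s+5)]^{4D}\right\}.
\end{equation}
The later bounds of Troncoso \cite{T} and of Canci, Troncoso and Vishkautsan \cite{CTV} count all rational preperiodic points. They are again exponential in $s$, because they rest on unit equations. Benedetto \cite{B} obtained the order $s\log s$ for polynomials, with a constant that depends on $\deg\phi$. Our main result is the following.

\begin{theorem}\label{main}
For every number field $K$ there is a constant $c(K)$ with the following property. If $\phi$ is an endomorphism of $\p_1$ over $K$ with good reduction outside a set $S$ of $s$ places, and $P\in\p_1(K)$ is preperiodic for $\phi$, then
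$$|O_\phi(P)|\le c(K)\,s^{4/3}(\log 2s)^{5/3}.$$
If the cycle in the orbit has length at most $\sqrt s\log 2s$, then $|O_\phi(P)|\le c(K)\,s\log 2s$.
\end{theorem}

The main part of the proof is an estimate for the tail, which is uniform in $K$.

\begin{theorem}\label{tail}
Let $q$ be the least norm of a prime of $K$ outside $S$. Then either $t\le q$, or $n\le q+1$ and
$$t\le q+C\left(s+(ns)^{2/3}(\log 2s)^{1/3}+n\,s^{1/3}(\log 2s)^{2/3}\right),$$
where $C$ is an absolute constant.
\end{theorem}

Since $q+1\le[12s\log(5s)]^D$, Theorem \ref{tail} replaces the factor $2^{16s-8}+3$ in \eqref{cp} by an absolute constant times $s^{1/3}(\log 2s)^{2/3}$. For short cycles it also gives the right leading constant.

\begin{corollary}\label{sharp}
Let $K=\Q$ and let $p_s$ be the $s$-th prime. Let $\eta(s)$ be the largest cardinality of a finite orbit with a cycle of length at most $\sqrt s$, over all $S$ with $|S|=s$ and all $\phi$ with good reduction outside $S$. Then
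$$p_s\le\eta(s)\le p_s+O\big(s(\log 2s)^{1/3}\big).$$
In particular $\eta(s)\sim s\log s$.
\end{corollary}

The examples behind the lower bound show that the order $s\log s$ is attained over every $K$. We expect that $O_K(s\log 2s)$ bounds all finite orbits, but we do not prove this. For periodic points we miss it by a factor $\log\log s$ (Theorem \ref{cycle}). The loss of $s^{1/3}$ occurs only when a long tail enters a long cycle. We do not treat the function field case of \cite{CP}, since our local estimates use that the valuation of a nonzero integer is at most logarithmic in its size.

We use no theorem on unit equations. As in \cite{MS2}, cross ratios of points of the orbit give $S$-units, and we estimate in two ways the rank of the multiplicative relations with small exponents among them. At one good prime, the logarithmic distance from the tail to the cycle doubles at each turn around the cycle. We deduce that $L$ turns around a long cycle produce nearly $L^3$ independent units. At the places of $S$, an argument of Sylvester--Gallai type shows that essentially only $O(s)$ of them can be independent.

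Several tools are borrowed. Lemma \ref{double} refines \cite[Lemma 4.1]{CP} and Troncoso's result on the integrality of tail points with respect to periodic points \cite{T}. Lemma \ref{scale} is a form of the theorem of Barthe \cite{Ba} and Forster \cite{F}, which Dvir and Hu \cite{DH} extended to subspaces and applied to Sylvester--Gallai problems. Proposition \ref{lower} is a $\pid$-adic analogue of the subspace design inequality of \cite{GK}. The idea of replacing unit equations by positivity arguments on nested congruence classes comes from the recent polynomial bound in the Erd\H os--Tur\'an problem on prime factors of sums, reported in \cite[\S B.3]{AB}.

Section \ref{prel} collects the tools. Section \ref{blc} treats cycles. Section \ref{bcfo} contains the proofs of Theorem \ref{tail}, Theorem \ref{main} and Corollary \ref{sharp}.

\section{Preliminaries}\label{prel}

Implied constants are absolute unless a subscript is shown. Note that $D\le2s$. We write $v_\pid$ for the valuation at $\pid$ with value group $\Z$. For a place $v$, let $|\cdot|_v$ extend the usual absolute value of $\Q_v$, and put $\epsilon_v=[K_v:\Q_v]/D$. The height $h(u)=\sum_v\epsilon_v\log^+|u|_v$ of $u\in K^*$ satisfies $\big|\epsilon_v\log|u|_v\big|\le h(u)$. For $u\ne1$ we have Liouville's inequalities
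\begin{equation}\label{liou}
h(u)\ge-\epsilon_v\log|u-1|_v-\log2,\qquad h(u)\ge\Big(\frac{v_\pid(u-1)}{2s}-1\Big)\log2 .
\end{equation}
For distinct points $a=[a_0:a_1]$ and $b=[b_0:b_1]$ put
$$\lambda_v(a,b)=-\epsilon_v\log\frac{|a_0b_1-a_1b_0|_v}{\|a\|_v\|b\|_v}\ge0,$$
with the Euclidean norm at archimedean places and the maximum norm elsewhere. At a prime $\pid$ we have $\lambda_\pid=\dpid\cdot(\log N\pid)/D$, where $\dpid$ is the logarithmic distance of \cite{MS2}. We set $\dpid(a,a)=\infty$. The product formula gives
\begin{equation}\label{prod}
\sum_v\lambda_v(a,b)=h_2(a)+h_2(b),\qquad\text{where } h_2(a)=\sum_v\epsilon_v\log\|a\|_v .
\end{equation}
The cross ratio $u=[a,a';b,b']=\frac{(a-b)(a'-b')}{(a-b')(a'-b)}$ of four distinct points satisfies
\begin{align}
\epsilon_v\log|u|_v&=\lambda_v(a,b')+\lambda_v(a',b)-\lambda_v(a,b)-\lambda_v(a',b'),\label{cr1}\\
\epsilon_v\log|u-1|_v&=\lambda_v(a,b')+\lambda_v(a',b)-\lambda_v(a,a')-\lambda_v(b,b').\label{cr2}
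\end{align}

\subsection{Reduction of cycles and tails}

For $\pid\notin S$ we have $\dpid(\phi(a),\phi(b))\ge\dpid(a,b)$, by \cite[Proposition 5.2]{MS2}. We also need the following result.

\begin{theorem}[Morton and Silverman \cite{MS1}, Zieve \cite{Z}]\label{ms}
Let $\deg\phi\ge2$ and let $\pid\notin S$ have residue characteristic $p$. The length of a cycle in $\p_1(K)$ has the form $mrp^e$, with $m\le N\pid+1$, $r\mid N\pid-1$ and $e\ge0$.
\end{theorem}

Write $x_i=\phi^i(P)$. Let $y_i$ be the unique point of the cycle such that $\phi^t(y_i)=\phi^t(x_i)$. Then $\phi(y_i)=y_{i+1}$ and $y_{i+n}=y_i$. Moreover $x_i=y_i$ exactly when $i\ge t$.

\begin{lemma}\label{double}
Let $\pid\notin S$. Suppose that $x_i\equiv x_j\pmod\pid$ for some $i<j$ with $i<t$. Then:
\begin{itemize}
\item[(a)] $x_c\equiv y_c\pmod\pid$ for all $c\ge i$;
\item[(b)] the points of the cycle are distinct modulo $\pid$;
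\item[(c)] $\dpid(x_{c+n},y_c)\ge2\,\dpid(x_c,y_c)$ for all $c\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
The reductions of $x_i$ and $y_i$ are periodic and have the same image under the $t$-th iterate of the reduced map. Hence they coincide, which gives (a).

In particular $x_{t-1}\equiv y_{t-1}$, and these two distinct points are both mapped to $y_t$. By $\pid$-integral invertible changes of coordinate in the source and the target, move $y_{t-1}$ and $y_t$ to $0$. Let $z_0$ be the coordinate of $x_{t-1}$. Then $\phi(z)=z(z-z_0)F(z)/G(z)$, where $F$ and $G$ are $\pid$-integral polynomials and $G(0)$ is a unit. Therefore
$$v_\pid(\phi(z))\ge v_\pid(z)+v_\pid(z-z_0)\qquad\text{if }v_\pid(z)>0 .$$
So a positive distance between two distinct points of the cycle would strictly increase after one turn. This is impossible, and (b) follows.

In (c) we may assume that $c+n<t$ and $\dpid(x_c,y_c)>0$. Choose $c'\equiv t-1\pmod n$ with $c\le c'<c+n$. The coordinate $z$ of $x_{c'}$ satisfies $\dpid(x_c,y_c)\le v_\pid(z)\le v_\pid(z_0)$. Hence $v_\pid(\phi(z))\ge2v_\pid(z)$, which gives (c).
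\end{proof}

\begin{corollary}\label{dist}
For $\pid\notin S$ and $i<j<t$, we have $\dpid(x_i,x_j)=\dpid(x_i,y_i)$ if $n\mid j-i$, and $\dpid(x_i,x_j)=0$ otherwise.
\end{corollary}

\begin{proof}
If $\dpid(x_i,x_j)>0$, then (a) and (b) give $\dpid(x_i,y_i)>0$ and $n\mid j-i$. Conversely, assume these two conditions. The lemma applies, because $y_i$ is a later point of the orbit. By (c) we have $\dpid(x_j,y_i)>\dpid(x_i,y_i)$, and the ultrametric inequality gives the claim.
\end{proof}

\subsection{Clusters at a place}

A family of sets, possibly with repetitions, is \emph{laminar} if any two of its members are nested or disjoint.

\begin{lemma}\label{tree}
Let $\Omega\subset\p_1(K)$ have $k\geq2$ points, let $B\subset\Omega$, and let $v$ be a place. Put $\theta_v=\epsilon_v\log k$ if $v$ is archimedean, and $\theta_v=0$ otherwise. There are a laminar family $\mathcal F_v$ of at most $k$ subsets of $\Omega$, weights $\ell_I>0$ for $I\in\mathcal F_v$, and a function $\psi_v\colon\Omega\to\R$ with the following properties, where
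$$G_v(a,b)=\sum_{I\in\mathcal F_v,\ a,b\in I}\ell_I.$$
\begin{itemize}
\item[(i)] $0\le G_v(a,b)+\psi_v(a)+\psi_v(b)-\lambda_v(a,b)\le\theta_v$ for $a\ne b$.
\item[(ii)] $|I\cap B|\le|B|/2$ for all $I\in\mathcal F_v$.
\item[(iii)] If $a\ne a'$ lie in $I$ and $b\ne b'$ lie in $\Omega\setminus I$, then
$$\epsilon_v\log\big|[a,a';b,b']-1\big|_v\le-\ell_I+2\theta_v.$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\hat\lambda(a,b)$ be the maximum, over all chains in $\Omega$ from $a$ to $b$, of the least value of $\lambda_v$ on a step of the chain. This function is ultrametric, and the triangle inequality for the chordal metric gives $0\le\hat\lambda-\lambda_v\le\theta_v$. For $\rho\ge0$, the relation ``$a=b$ or $\hat\lambda(a,b)>\rho$'' is an equivalence relation. As $\rho$ varies, its classes with at least two elements form a laminar family of fewer than $k$ sets. Each such set $I$ is a class for $\rho$ in an interval $[\rho_0,\rho_1)$. Put $\ell_I=\rho_1-\rho_0$. Then $G_v=\hat\lambda$, so (i) holds with $\psi_v=0$.

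In the situation of (iii) we have $\hat\lambda(a,a')\ge\rho_1$. Both $\hat\lambda(a,b')$ and $\hat\lambda(a',b)$ are at most $\rho_0$, and $\hat\lambda(b,b')$ is at least the smaller of the two. So (iii) follows from \eqref{cr2}.

Finally, replace each $I$ that violates (ii) by its complement $I^c$. These sets $I$ form a chain, and each remaining member is contained in $I$ or disjoint from $I$. Hence the family stays laminar. Property (iii) is symmetric in $I$ and $I^c$. The identity $1_I(a)1_I(b)=1_{I^c}(a)1_{I^c}(b)+1_I(a)+1_I(b)-1$ shows that (i) survives with a new $\psi_v$.
\end{proof}

Note that $\sum_v\theta_v=\log k$, and that laminarity gives $G_v(b,b')\ge\min\{G_v(a,b),G_v(a,b')\}$.

\subsection{Subspaces and lattices}

We include a proof of the version of \cite{Ba,F,DH} that we need.

\begin{lemma}\label{scale}
Let $(V_a)$ be a finite family of subspaces of a real vector space $V$ of finite dimension $r$. Suppose that $\sum_a\dim(V_a\cap W)<\kappa\dim W$ for every subspace $W\ne0$. Then $V$ has an inner product for which the orthogonal projections $\Pi_a$ onto $V_a$ satisfy $\sum_a\Pi_a\le\kappa\,\mathrm{Id}$.
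\end{lemma}

\begin{proof}
Fix any inner product, and let $\omega_a$ generate the top exterior power of $V_a$. For $g\in\mathrm{GL}(V)$ put
$$\Phi(g)=\sum_a\log\|g\omega_a\|-\kappa\log|\det g|+\tr(gg^{T}).$$
Take a minimizing sequence. We may assume that its terms are symmetric with eigenvalues $e^{\tau_1}\le\dots\le e^{\tau_r}$, and that their orthonormal eigenbases converge to a basis $b_1,\dots,b_r$. Let $W_j=\langle b_1,\dots,b_j\rangle$, and let $J_a$ be the set of $j$ with $V_a\cap W_j\ne V_a\cap W_{j-1}$. The coefficient of $\bigwedge_{j\in J_a}b_j$ in $\omega_a$ is nonzero. So $\log\|g\omega_a\|\ge\sum_{j\in J_a}\tau_j-O(1)$ along the sequence, with a constant depending on the sequence. Put $\gamma_j=\kappa j-\sum_a\dim(V_a\cap W_j)>0$. Partial summation gives
$$\Phi(g)\ge\sum_{j<r}\gamma_j(\tau_{j+1}-\tau_j)-\gamma_r\tau_r+e^{2\tau_r}-O(1).$$
Thus the $\tau_j$ stay bounded, and $\Phi$ attains its minimum at some $g$. Differentiating $\Phi(e^{xT}g)$ at $x=0$, for all symmetric $T$, shows that the projections onto the spaces $gV_a$ add up to $\kappa\,\mathrm{Id}-2gg^T$. Now pull back the inner product by $g$.
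\end{proof}

For a subgroup $\Lambda\subset\Z^r$, let $\det\Lambda\ge1$ be its covolume in its real span, with $\det0=1$. If $\mathrm{pr}$ is a coordinate projection, then
\begin{equation}\label{covol}
\begin{split}
\det(\Lambda\cap\ker\mathrm{pr})\,\det(\mathrm{pr}\,\Lambda)&\le\det\Lambda,\\
\det(\Lambda\cap\Lambda')\,\det(\Lambda+\Lambda')&\le\det\Lambda\,\det\Lambda'.
\end{split}
\end{equation}
These standard inequalities (cf.\ \cite{Gr}) hold because the isomorphisms $\Lambda/(\Lambda\cap\ker\mathrm{pr})\to\mathrm{pr}\,\Lambda$ and $\Lambda/(\Lambda\cap\Lambda')\to(\Lambda+\Lambda')/\Lambda'$ do not increase the quotient norms.

\section{Bound for the length of a cycle}\label{blc}

Here $\varphi$ denotes Euler's function. We apply Theorem \ref{ms} at a prime chosen by a sieve.

\begin{theorem}\label{cycle}
The length $n$ of a cycle in $\p_1(K)$ satisfies $\varphi(n)\ll_Ks\log2s$. In particular $n\ll_Ks\log(2s)\log\log(16s)$.
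\end{theorem}

\begin{proof}
We may assume that $n$ is large in terms of $K$. If $\deg\phi=1$, then $\phi$ has order $n$ in $\mathrm{PGL}_2(K)$, and so $\varphi(n)\le2D$. Assume $\deg\phi\ge2$.

Let $F$ be the Galois closure of $K$. Choose an even integer $f$ such that $\Q(\zeta_f)$ contains the maximal abelian subfield of $F$. Put $X=n/(2f)$ and $Y=\mathrm{Li}(X)/[F(\zeta_f):\Q]$. Let $\mathcal P$ be the set of primes $p\le X$ that split completely in $F(\zeta_f)$. The Siegel--Walfisz theorem for $F$ \cite{Go} gives, for any fixed $c,c'>0$ and all $j\le(\log X)^{c}$,
$$\#\{p\in\mathcal P: j\mid(p-1)/f\}=\frac{\mathrm{Li}(X)}{[F(\zeta_{fj}):\Q]}+r_j=\gamma(j)Y+r_j,\qquad r_j\ll_{K,c,c'}\frac X{(\log X)^{c'}}.$$
Here $\gamma(j)=\varphi(f)/\varphi(fj)$ is multiplicative, $\gamma(2)=1/2$, and $\gamma(l)\le1/(l-1)$ for odd primes $l$.

Put $z=(\log X)^3$. By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, there is an absolute constant $c_0$ such that at least
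$$\frac Y2\prod_{l\mid n,\ l\le z}(1-\gamma(l))-\sum_{j\le z^{c_0}}|r_j|\ \gg_K\ \frac{\varphi(n)}{\log n}$$
primes $p\in\mathcal P$ have $(p-1)/f$ coprime to all primes $l\mid n$ with $l\le z$. We discard the $O(X/\log^2X)$ primes $p$ for which $p-1$ is divisible by a prime $l\mid n$ with $l>z$, and also the primes dividing $n$. Since $\varphi(n)\gg n/\log\log n$, there remain $\gg_K\varphi(n)/\log n$ primes. Each of them satisfies $p\nmid n$ and $\gcd(n,p-1)\le f$.

If a prime of $K$ above such a $p$ were outside $S$, Theorem \ref{ms} would give $n\le(p+1)f\le n/2+f$, which is false. Hence $s\gg_K\varphi(n)/\log n$. This implies $\log n\ll_K\log2s$, and both assertions follow.
\end{proof}

This is the only step of the paper in which the constant is not effective.

\section{Bound for the cardinality of a finite orbit}\label{bcfo}

Until the end of the proof of Theorem \ref{tail} we assume $t>q$. Fix $\pid_0\notin S$ of norm $q$, and write $v_0=v_{\pid_0}$. Two of $x_0,\dots,x_{q+1}$ are congruent modulo $\pid_0$, so Lemma \ref{double} applies with some $i\le q$. In particular $n\le q+1$.

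Let $L\ge2$ be an integer with $t\ge q+4nL$. For $0\le i<4L$ and $0\le r<n$, we say that the tail point $a=x_{q+in+r}$ has \emph{level} $i$ and lies on the \emph{strand} $r$. The \emph{centre} of this strand is $y_{q+r}$, and the \emph{depth} of $a$ is $d(a)=\delta_{\pid_0}(a,y_{q+r})$. The depth is nondecreasing along the tail. By Lemma \ref{double}, it at least doubles from one level of a strand to the next, and it is at least $2^i$ at level $i$.

Call a point \emph{low} if its level lies in $[L,2L)$, and \emph{high} if its level lies in $[3L,4L)$. Let $a,a'$ be high and let $b,b'$ be low. By Corollary \ref{dist} and \eqref{cr1}, the cross ratio $[a,a';b,b']$ is an $S$-unit if all four points lie on one strand. The same is true if the strands of $a,a'$ differ from those of $b,b'$.

\subsection{Short cycles}

\begin{proposition}\label{short}
We have $t\le q+O(ns)$.
\end{proposition}

\begin{proof}
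Suppose that $t\ge q+4nL$, where $L/s$ exceeds a large absolute constant. Let $P_i$ be the point of level $i$ on one fixed strand, and let $d_i$ be its depth. Consider the $(L-1)^2$ units
$$u_{il}=[P_i,P_{i+1};P_l,P_{l-1}],\qquad 3L\le i<4L-1,\quad L<l<2L.$$
By \eqref{cr2} and Corollary \ref{dist} we have $v_0(u_{il}-1)=d_i-d_l$. By the doubling of depths, these numbers are at least $2^L$, and any two of them differ by at least $2^L$.

Apply Lemma \ref{tree} at each $v\in S$ to the $2L$ low and high points of the strand, with $B=\emptyset$. By \eqref{cr1}, the number $\epsilon_v\log|u_{il}|_v$ is within $2\theta_v$ of $\sum_{I\in\mathcal F_v}c_{I,il}\ell_I$, for integers $c_{I,il}$ of absolute value at most $2$. There are at most $2sL\le(L-1)^2/2$ sets $I$ in all. Siegel's lemma gives integers $e_{il}$, not all zero, with $|e_{il}|\le2L^2$ and $\sum_{i,l}c_{I,il}e_{il}=0$ for every $I$. Hence $u=\prod u_{il}^{e_{il}}$ has height at most $4L^4\log2L$.

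On the other hand, $v_0(u_{il}-1)>D$. So for $e_{il}\ne0$ we have
$$v_0(u_{il}^{e_{il}}-1)=d_i-d_l+v_0(e_{il}),\qquad 0\le v_0(e_{il})\le D\log_2(2L^2)<2^L.$$
These valuations are pairwise distinct. Thus $u\ne1$ and $v_0(u-1)\ge2^L$, which contradicts \eqref{liou}.
\end{proof}

\subsection{A space of units}\label{setup}

Now assume $n\ge100$. For a large absolute constant $C_1$ put
\begin{gather*}
L=\Big\lceil C_1\Big(\frac sn+\Big(\frac{s^2\log2s}n\Big)^{1/3}+(s\log^22s)^{1/3}\Big)\Big\rceil,\\
g=\lceil\log_2L\rceil,\qquad M=\Big\lfloor\frac L{2g}\Big\rfloor,\qquad m=\min\Big\{\Big\lfloor\frac n2\Big\rfloor,\Big\lfloor\frac M{16}\Big\rfloor\Big\}.
\end{gather*}
We suppose that $t\ge q+4nL$ and derive a contradiction.

Let $A$ be the set of high points on $\min\{\lfloor n/2\rfloor,50s\}$ strands, and let $B$ be the set of low points on $m$ other strands. Put $k=|A|+|B|$ and $N=|B|-1$. Then $|A|\ge50L$, and
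\begin{equation}\label{large}
M,\quad N,\quad\frac{|A|}s,\quad\frac{|A|N}{s^2},\quad\frac{MN}s,\quad\frac{2^L}{k^{10}}
\end{equation}
all tend to infinity with $C_1$, uniformly in $n$ and $s$. This follows from the definition of $L$ and the estimates
\begin{gather*}
|A|\gg L\min\{n,s\},\qquad N\gg\min\{nL,\ L^2/\log L\},\qquad M\gg L/\log L,\\
\log L\ll\log C_1\log2s,\qquad k\ll L^4.
\end{gather*}
In particular we may assume that $k\ge8s$ and $2^L\ge k^{10}$.

Let $E\subset\Z^B$ be the group of vectors with sum zero; its rank is $N$. For an integer matrix $\xi\in\Z^A\otimes\Z^B$ with zero row sums and zero column sums, put
$$u(\xi)=\prod_{a\in A,\ b\in B}(a-b)^{\xi_{ab}}.$$
This is a product of cross ratios, since $u\big(([a]-[a'])\otimes([b]-[b'])\big)=[a,a';b,b']$. So it is independent of the coordinate, and it is an $S$-unit. Let $\mathcal R$ be the group generated by the matrices $\xi$ with $u(\xi)=1$ and Euclidean norm at most $k^8$. Hadamard's inequality gives $\det\mathcal R\le k^{8k^2}$. Define
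$$V=(\R^A\otimes E)/(\R\otimes\mathcal R),$$
and let $V_a\subset V$ be the span of the image of $[a]\otimes E$. Thus $\dim V_a\le N$.

\subsection{A lower bound from the good prime}

\begin{proposition}\label{lower}
Let $a_1,\dots,a_M\in A$ lie on one strand, with levels increasing by at least $g$ at each step. Then $\dim(V_{a_1}+\dots+V_{a_M})\ge(M-2m)N$.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be the valuation ring of $K_{\pid_0}$ and let $\pi$ be a uniformizer. By Lemma \ref{double}(b), we can choose a coordinate $z$ over $\mathcal O$ in which the centre of our strand is $0$ and the centre of another strand of $A$ is $\infty$. The points of $B$ are then units of $\mathcal O$. Let $z_i$ be the coordinate of $a_i$, and put $z_{M+1}=0$. Since $2^g\ge2m+1$, we have $z_i^{2m+1}\mid z_{i+1}$. For $e\in E$ put
$$f_e(z)=\prod_{b\in B}(1-z/b)^{e_b}\in1+z\mathcal O[[z]].$$
Let $\mathcal R'\subset E^M$ consist of the elements of $\mathcal R$ supported on the rows $a_1,\dots,a_M$. We must show that $\rk\mathcal R'\le2mN$.

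\emph{Step 1: separating the rows.} Every $(e_1,\dots,e_M)\in\mathcal R'$ satisfies $\prod_if_{e_i}(z_i)=1$. Let $E_i\subset E$ be the group of $i$-th rows of those elements of $\mathcal R'$ whose first $i-1$ rows vanish. Then
\begin{equation}\label{Ei}
f_e(z_i)\equiv1\pmod{z_{i+1}}\qquad\text{for }e\in E_i .
\end{equation}
Moreover $\sum_i\rk E_i=\rk\mathcal R'$, and \eqref{covol} gives $\prod_i\det E_i\le\det\mathcal R'\le\det\mathcal R$.

\emph{Step 2: rearranging the $E_i$ into a chain.} Put $\Lambda_{0,i}=E$ for all $i$. For $j\ge1$ put $\Lambda_{j,M+1}=0$ and
$$\Lambda_{j,i}=\Lambda_{j,i+1}+(E_i\cap\Lambda_{j-1,i+1}),\qquad i=M,\dots,1 .$$
By induction $\Lambda_{j,i}\subset\Lambda_{j-1,i}$, and $\Lambda_{j,i}=0$ for $j>M+1-i$. For fixed $i$ write $T_j=E_i\cap\Lambda_{j,i+1}$, so that $T_0=E_i$. The groups $\Lambda_{j,i+1}$ and $T_{j-1}$ have sum $\Lambda_{j,i}$ and intersection $T_j$. We apply the rank formula and \eqref{covol} to these pairs, and telescope over $j$ and then over $i$. The result is
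\begin{equation}\label{sort}
\sum_{j\ge1}\rk\Lambda_{j,1}=\rk\mathcal R',\qquad\prod_{j\ge1}\det\Lambda_{j,1}\le k^{8k^2}.
\end{equation}
We claim that
\begin{equation}\label{jet}
f_e\equiv1\pmod{(z_i,z^{j+1})}\qquad\text{for }e\in\Lambda_{j,i}\text{ and }0\le j\le2m .
\end{equation}
This is clear if $j=0$ or $i=M+1$, and the vectors $e$ satisfying the congruence form a group. By descending induction on $i$, it suffices to treat $e\in E_i\cap\Lambda_{j-1,i+1}$. For such $e$, the coefficients of $z,\dots,z^{j-1}$ in $f_e$ are divisible by $z_{i+1}$, and hence by $z_i^{j+1}$. If $c$ is the coefficient of $z^j$, then \eqref{Ei} gives $cz_i^j\equiv0\pmod{z_i^{j+1}}$. So $z_i\mid c$, which proves \eqref{jet}.

\emph{Step 3: a zero estimate.} By \eqref{sort} it is enough to prove that $\Lambda_{2m,1}=0$. Suppose not. By \eqref{sort} and Minkowski's theorem, this group contains a vector $e\ne0$ of norm at most $k^{9k^2}$. Its nonzero entries satisfy $v_0(e_b)\le9Dk^2\log_2k<2^L$. By \eqref{jet},
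\begin{equation}\label{logder}
\frac{f_e'}{f_e}=\sum_{b\in B}\frac{e_b}{z-b}\equiv0\pmod{(z_1,z^{2m})}.
\end{equation}
Consider a strand of $B$ on which $e$ is not identically zero. Let $y$ be its centre, and let $b_0$ be its point of least level with $e_{b_0}\ne0$. Its contribution to the sum is
$$\frac{\alpha_y}{z-y}+\frac{\beta_y}{(z-y)^2}+\sum_b\frac{e_b(b-y)^2}{(z-y)^2(z-b)},\qquad\alpha_y=\sum_be_b,\quad\beta_y=\sum_be_b(b-y),$$
where $b$ runs over the strand. The third term lies in $\pi^{2d(b_0)}\mathcal O[[z]]$. Since $v_0(e_{b_0})<2^L\le d(b_0)$ and depths double, we have
$$v_0(\beta_y)=d(b_0)+v_0(e_{b_0})<2d(b_0)\le v_0(z_1).$$
Let $\mu$ be the least valuation among all the $\alpha_y$ and $\beta_y$. Then the reduction of $\pi^{-\mu}f_e'/f_e$ has the form
$$\sum_y\Big(\frac{\tilde\alpha_y}{z-\tilde y}+\frac{\tilde\beta_y}{(z-\tilde y)^2}\Big),$$
with coefficients that are not all zero. The points $\tilde y$ are distinct and nonzero, and there are at most $m$ of them. So this is a nonzero rational function with a numerator of degree at most $2m-1$. By \eqref{logder} it vanishes to order at least $2m$ at $0$, a contradiction.
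\end{proof}

\subsection{An upper bound from the places of $S$}

The group of $S$-units has rank less than $s$, but the relations that this provides may have arbitrarily large exponents. The next result shows that enough of them have small exponents. Put $\sigma=2s+N$.

\begin{proposition}\label{upper}
There is a subspace $V_0\subset V$ with $\dim V_0\le400\sigma$ such that, for at least half of the points $a\in A$, the image of $V_a$ in $V/V_0$ has dimension at most $3N/4$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{tree} to $\Omega=A\cup B$ and $B$ at each $v\in S$. Put $G=\sum_{v\in S}G_v$ and $w_a=h_2(a)-\sum_{v\in S}\psi_v(a)+\frac12\log k$. By \eqref{prod} and Corollary \ref{dist}, distinct points $a,b\in\Omega$ satisfy
\begin{equation}\label{G}
\begin{split}
G(a,b)&\le w_a+w_b\quad\text{always},\\
G(a,b)&\ge w_a+w_b-\log k\quad\text{if $a,b$ lie on different strands}.
\end{split}
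\end{equation}
Let $H=\max_{a\in\Omega}w_a$. By \eqref{cr1} and Lemma \ref{tree}(i), a cross ratio $[a,a';b,b']$ with $a,a'\in A$ and $b,b'\in B$ has height at most $G(a,b')+G(a',b)+2\log k\le4H+2\log k$. If $a$ and $a'$ lie on one strand, this cross ratio is congruent to $1$ modulo $\pid_0^{2^L}$. So \eqref{liou} gives $H\ge k^8$, and all these cross ratios have height at most $5H$.

\emph{Step 1: most of the $w_a$ are large.} This is Runge's argument. Let $w_{a_0}=H$, and consider the points $b$ outside the strand of $a_0$ with $0\le w_b<H/(4s)$. By \eqref{G}, each of them satisfies $G_v(a_0,b)\ge H/(2s)$ for some $v\in S$. Two such points $b,b'$ with the same $v$ would give $w_b+w_{b'}\ge G_v(b,b')\ge H/(2s)$, which is false. So there are at most $s$ such points. Since $G\ge0$, at most one $w_b$ is negative. Thus the set $A_1=\{a\in A\mid w_a\ge H/(4s)\}$ satisfies
$$|A\setminus A_1|\le L+s+1.$$
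Call a member $I$ of one of the families $\mathcal F_v$ \emph{long} if $\ell_I\ge H/k^3$. The other members have total weight at most $sH/k^2\le H/(8s)$. Hence, for $a,b\in A_1$ on different strands,
\begin{equation}\label{cover}
\sum_{I\text{ long},\ a,b\in I}\ell_I\ \ge\ \frac{w_a+w_b}2 .
\end{equation}

\emph{Step 2: a long set gives a small subspace.} Let $I\in\mathcal F_v$ be long. Consider the matrices $([a]-[a'])\otimes([b]-[b'])$ with $a,a'\in A\cap I$ and $b,b'\in B\setminus I$. We show that any $2s$ of them, say $\xi_1,\dots,\xi_{2s}$, are linearly dependent in $V$.

Put $Q=k^6$. For the $Q^{2s}$ choices of integers $0\le c_j<Q$, the unit $u=u(\sum c_j\xi_j)$ has its logarithmic vector $(\epsilon_{v'}\log|u|_{v'})_{v'\in S}$ in $[-10sQH,10sQH]^s$. Cut this cube into $(Q^2-1)^s$ equal cubes. Two choices fall in the same one. Their difference is a combination $\xi=\sum c_j\xi_j$, with $|c_j|<Q$ not all zero, such that
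$$h(u(\xi))\le40s^2H/Q\le H/k^4 .$$
We have $\sum|c_j|\le k^7$ and $\ell_I\ge k^5$. So Lemma \ref{tree}(iii) gives
$$\epsilon_v\log|u(\xi)-1|_v\le-\ell_I+\log(4k^9).$$
If $u(\xi)\ne1$, then \eqref{liou} yields $h(u(\xi))\ge H/k^3-\log(8k^9)>H/k^4$, a contradiction. Hence $u(\xi)=1$. As $\|\xi\|\le2k^7$, we get $\xi\in\mathcal R$, which is the required dependence.

Let $E^I\subset E$ consist of the vectors supported outside $I$. By Lemma \ref{tree}(ii), its corank is at most $(N+1)/2$. By what we have just shown, the images of the groups $[a]\otimes E^I$, for $a\in A\cap I$, span a subspace $U_I\subset V$ of dimension at most $2s+N=\sigma$.

\emph{Step 3: the choice of $V_0$.} Put $\kappa=|A|N/(400\sigma)$. Among the subspaces $W\subset V$ that maximize $\sum_{a\in A}\dim(V_a\cap W)-\kappa\dim W$, let $V_0$ be one of largest dimension. The maximum is nonnegative, so $\dim V_0\le|A|N/\kappa=400\sigma$.

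Denote images in $V/V_0$ by a bar. For $W\supset V_0$ we have $\dim(\bar V_a\cap\bar W)=\dim(V_a\cap W)-\dim(V_a\cap V_0)$. So the spaces $\bar V_a$ satisfy the hypothesis of Lemma \ref{scale}. We obtain orthogonal projections $\Pi_a$ onto $\bar V_a$ with $\sum_a\Pi_a\le\kappa\,\mathrm{Id}$.

\emph{Step 4: a second moment.} Let $X$ be the set of $a\in A_1$ with $\dim\bar V_a>3N/4$, and put $w=\sum_{a\in X}w_a$. We estimate
$$\Sigma=\sum_I\ell_I\sum_{a,b\in X\cap I}\tr(\Pi_a\Pi_b),$$
where $I$ runs over the long sets with $|X\cap I|\ge2$.

For $a\in X\cap I$ we have $\dim(\bar V_a\cap\bar U_I)\ge3N/4-(N+1)/2\ge N/5$. Let $\Pi$ be the orthogonal projection onto $\bar U_I$. Then $\tr(\Pi\,\Pi_a)\ge N/5$ and $\tr\Pi^2\le\sigma$. By the Cauchy--Schwarz inequality, the inner sum in $\Sigma$ is at least $|X\cap I|^2N^2/(25\sigma)$. A strand contains at most $L$ points of $X$, so \eqref{cover} gives
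$$\Sigma\ge\frac{N^2}{25\sigma}\,(|X|-L)\,w .$$
In the other direction, $\tr(\Pi_a\Pi_b)\ge0$ and $\sum_b\tr(\Pi_a\Pi_b)\le\kappa N$. By \eqref{G}, the terms of $\Sigma$ with $a\ne b$ contribute at most
$$\sum_{a,b\in X}(w_a+w_b)\tr(\Pi_a\Pi_b)\le2\kappa Nw.$$
To treat the terms with $a=b$, fix $v$. As $\mathcal F_v$ is laminar, we can order $X$ so that each $X\cap I$ with $I\in\mathcal F_v$ is an interval. If $|X\cap I|\ge2$, then $|X\cap I|$ is at most twice the number of consecutive pairs in $X\cap I$. Hence the sum of $\ell_I|X\cap I|$ over these $I$ is at most twice the sum of $G_v$ over all consecutive pairs. By \eqref{G}, it is therefore at most $4w$. Summing over $v$, we see that the terms with $a=b$ contribute at most $4sNw$.

Comparing the two bounds gives
$$|X|\le L+\frac{25\sigma(2\kappa+4s)}N=L+\frac{|A|}8+100s+\frac{200s^2}N .$$
By Step 1, \eqref{large} and $|A|\ge50L$, we conclude that $|X|+|A\setminus A_1|\le|A|/2$.
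\end{proof}

\subsection{Proof of Theorems \ref{tail} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{tail}]
Let $t>q$. We have seen that $n\le q+1$. If $n<100$, Proposition \ref{short} gives the result. Otherwise it suffices to show that $t<q+4nL$, with $L$ as in Subsection \ref{setup}.

Suppose not, and take $V_0$ from Proposition \ref{upper}. Some strand contains at least $L/2$ points $a\in A$ for which the image of $V_a$ in $V/V_0$ has dimension at most $3N/4$. Among them we can choose $M$ points whose levels are at least $g$ apart. Since $2m\le M/8$, Proposition \ref{lower} gives
$$\tfrac78MN\le400(2s+N)+\tfrac34MN .$$
This is false when $M$ and $MN/s$ are large, contradicting \eqref{large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The prime ideal theorem gives $q\ll_Ks\log2s$. If $t\le q$, then $|O_\phi(P)|\le q+n$, and the first bound follows from Theorem \ref{cycle}. If $t>q$, then $n\le q+1\ll_Ks\log2s$, and it follows from Theorem \ref{tail}. Finally, if $n\le\sqrt s\log2s$, Theorem \ref{tail} gives $t+n\le q+O(s\log2s)$.
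\end{proof}

\subsection{Proof of Corollary \ref{sharp}}

The set $S$ contains $s-1$ primes, so $q\le p_s$. The upper bound is then Theorem \ref{tail} with $n\le\sqrt s$.

For the lower bound, put $p=p_s$ and let $S$ consist of $\infty$ and the primes below $p$. Fix any $n$ with $1\le n\le p$. Lagrange interpolation gives a polynomial $f$ of degree less than $p$, with $S$-integral coefficients, such that $f(j)=j+1$ for $0\le j\le p-2$ and $f(p-1)=p-n$. The polynomial
$$\phi(z)=f(z)+z(z-1)\cdots(z-p+1)$$
is monic and $S$-integral, so it has good reduction outside $S$. The orbit of $0$ has $p$ points and ends in a cycle of length $n$. This proves the corollary. Over a number field of degree $D$, the same polynomial has good reduction outside at most $Ds$ places. So the second bound of Theorem \ref{main} has the optimal order for every $K$. \qed

\end{document}
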